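\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CD}{{\sf CD}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\MCP}{{\sf MCP}}
\newcommand{\Ch}{{\sf Ch}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{{\sf d}}
\renewcommand{\d}{\,{\mathrm d}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title[Normed tangents of $\CD(K,N)$ spaces]
{Normed tangents of $\CD(K,N)$ spaces under a one-sided condition on the norms}
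\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $\CD(K,N)$ spaces whose Cheeger norm is, at almost every point, either $2$-uniformly smooth or
$2$-uniformly convex. We show that at almost every point the rescalings of such a space approach
finite-dimensional normed spaces along a set of scales of logarithmic density one. In particular, almost every
point has a normed tangent. We assume neither nonbranching, nor density bounds, nor uniqueness of tangents.
The main step is an isometric rigidity theorem for $\CD(0,N)$ spaces that admit a submetry onto a normed space
of their own Cheeger dimension.
\end{abstract}

\maketitle

\section{Introduction}

The curvature-dimension condition $\CD(K,N)$ of Sturm \cite{S1,S2} and of Lott and Villani \cite{LV} expresses a
lower Ricci curvature bound through convexity of entropy along optimal transports. It holds in normed spaces and,
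more generally, in Finsler manifolds with weighted Ricci curvature bounded below \cite{O}. One therefore expects a
$\CD(K,N)$ space to look like a normed space near almost every point.

In the Riemannian subclass $\RCD(K,N)$ this is well understood. Gigli's splitting theorem \cite{G} led to the
existence of Euclidean tangents at almost every point \cite{GMR}, then to rectifiability \cite{MN}, and finally to
constancy of the dimension \cite{BS}. Outside this subclass the first link of the chain is missing. Ketterer and
Rajala \cite{KR} showed that under the weaker measure contraction property $\MCP(0,N)$ a space containing a line
need not split even topologically, and they asked what the tangents of such spaces are. Magnabosco \cite{M} later
found the same failure of splitting in $\CD(0,N)$ spaces.

The known results that do without the Riemannian assumption rely on information about the volume of small balls.
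Magnabosco, Mondino and Rossi \cite{MMR} studied spaces with unique tangents and positive finite densities, using
Le Donne's theorem \cite{LD} that unique tangents are Carnot groups. Magnabosco and Rossi \cite{MR} recently proved
that non-abelian sub-Finsler Carnot groups are never $\CD(K,N)$. They concluded that a $\CD(K,N)$ space with
positive finite densities is rectifiable exactly when its tangents are almost everywhere unique. Li \cite{Li}
removed the uniqueness assumption in the noncollapsed case, where the upper $N$-density is finite. For a collapsed
space whose tangents might be non-unique, these results do not provide even one normed tangent.

We obtain normed tangents with no assumption on volumes or on uniqueness. Our hypothesis concerns only the norm
which Cheeger's differentiable structure \cite{C} puts on the cotangent space $T_x^*X$. Recall that a norm is
\emph{$2$-uniformly smooth}, respectively \emph{$2$-uniformly convex}, if for some $\Lambda\ge1$ and all $p,q$
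\begin{align}
 |p+q|^2+|p-q|^2&\le 2|p|^2+2\Lambda|q|^2,\qquad\text{respectively}\label{eq:S}\\
 |p+q|^2+|p-q|^2&\ge 2|p|^2+2\Lambda^{-1}|q|^2.\label{eq:C}
\end{align}
Duality interchanges the two properties \cite{BCL}. We need just one of them. This allows every norm that is $C^2$
away from the origin, even when its unit sphere has flat pieces. It allows all the $\ell^p$ norms with
$1<p<\infty$, and also $2$-uniformly convex norms with corners.

For $x\in X$ and $r>0$ write
\[
 X_{x,r}=\bigl(X,\;r^{-1}\sfd,\;\mm(B(x,r))^{-1}\mm,\;x\bigr).
\]
Let $\cN$ be the family of normed spaces of dimension at most $N$, pointed at the origin and equipped with the
Lebesgue measure that gives mass one to the unit ball.

\begin{theorem}\label{thm:main}
Let $(X,\sfd,\mm)$ be a $\CD(K,N)$ space with $1<N<\infty$. The following holds at $\mm$-almost every point $x$
for which $T^*_xX$ is $2$-uniformly smooth or $2$-uniformly convex. For every neighbourhood $\mathcal U$ of $\cN$
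in the pointed measured Gromov--Hausdorff topology,
\[
 \lim_{T\to\infty}\frac1T\,\bigl|\{t\in[0,T]\,:\,X_{x,e^{-t}}\in\mathcal U\}\bigr|=1.
\]
In particular, some tangent of $X$ at $x$ is a normed space with Lebesgue measure.
\end{theorem}

The constant $\Lambda$ may depend on the point. When $X$ is $\RCD(K,N)$ the hypothesis is automatic, and the last
assertion corresponds to the theorem of Gigli, Mondino and Rajala \cite{GMR}. Here are two consequences.

\begin{corollary}\label{cor}
\begin{enumerate}
\item Let $X$ be a $\CD(K,N)$ space in which almost every cotangent norm is $2$-uniformly smooth or $2$-uniformly
convex. If $r^{-s}\mm(B(x,r))$ stays bounded away from $0$ and $\infty$ as $r\to0$ for each $x$ in a set of positive
measure, then $s$ is an integer.
\item Let $X$ be a pointed measured Gromov--Hausdorff limit of $\CD(K,N)$ spaces, for instance of reversible Finsler
manifolds. Suppose that their cotangent norms all satisfy \eqref{eq:S}, or all satisfy \eqref{eq:C}, with a common
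$\Lambda$. Then the conclusion of Theorem \ref{thm:main} holds at almost every point of $X$, whether or not the
sequence collapses.
\end{enumerate}
\end{corollary}

The substitute for the splitting theorem is a rigidity result which uses lines in all directions at once. Let $V$ be
a finite-dimensional normed space, and put $H(p)=|p|^2/2$ for $p\in V^*$.

\begin{definition}
A vector $v\in V$ is \emph{elliptic} if there are $\xi\in V^*$ and $a\ge1$ such that the function
$B(p)=H(\xi+p)-H(\xi)-p(v)$ satisfies
\begin{equation}\label{eq:elliptic}
 a^{-1}|p|^2\le B(p)\le a|p|^2\qquad\text{for all }p\in V^*.
\end{equation}
\end{definition}

The elliptic vectors span $V$ as soon as the unit sphere has positive Gauss curvature, in the sense of Alexandrov,
on a set of positive measure. The rest of the sphere may be arbitrary.

\begin{theorem}\label{thm:rigid}
Let $(Y,\sfd,\mm)$ be a $\CD(0,N)$ space and let $\varphi\colon Y\to V$ be a submetry onto a normed space that is
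spanned by its elliptic vectors. If the Cheeger dimension of $Y$ is at most $\dim V$, then $\varphi$ is an isometry
and $\varphi_\sharp\mm$ is a multiple of the Lebesgue measure.
\end{theorem}

Both theorems fail under the measure contraction property. The Heisenberg group satisfies $\MCP(0,5)$ \cite{J}, has
Euclidean cotangent norms and Cheeger dimension two, and admits a submetry onto the Euclidean plane.

As in Gigli's work \cite{G}, we construct the flow along a family of parallel lines and show that it preserves
Sobolev functions. The linear heat flow and the Bochner inequality are not available here. Instead we perturb the
flow by one step of the scheme of Jordan, Kinderlehrer and Otto \cite{JKO}, and we control the perturbation by an
inequality of HWI type \cite{OV}. The idea of examining transports close to a line through the behaviour of $H$ near
one covector also appears, for Heisenberg groups, in \cite{MR}. To pass from Theorem \ref{thm:rigid} to Theorem
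\ref{thm:main} we use recurrence of the rescalings, in the spirit of Furstenberg \cite{F} and Hochman \cite{H}.

Our results fall short of the conjectured rectifiability of $\CD(K,N)$ spaces in two ways. We do not show that the
normed tangent is unique, and we do not treat all norms. Thus the following questions remain.

\begin{question}\label{q:1}
Under the hypothesis of Theorem \ref{thm:main}, is the tangent unique almost everywhere?
\end{question}

\begin{question}\label{q:2}
Does Theorem \ref{thm:rigid} hold for every finite-dimensional normed space $V$?
\end{question}

\section{Preliminaries}

Metric measure spaces are complete and separable, and their measures are locally finite with full support. We use
Sturm's definition of $\CD(K,N)$ \cite{S2}, with $1<N<\infty$. A $\CD(K,N)$ space is proper, geodesic and locally
doubling, and it supports a weak local $(1,1)$-Poincar\'e inequality \cite{S2,R}. The constants depend only on $K$,
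$N$ and an upper bound for the radius. When $K=0$ they depend only on $N$, and volumes of balls grow at most
polynomially. Pointed $\CD(-1,N)$ spaces normalized by $\mm(B(o,1))=1$ form a compact metrizable space $\cM$ under
pointed measured Gromov--Hausdorff convergence; see \cite{V,GMS}. The family $\cN$ is a closed subset of $\cM$. A
\emph{tangent} of $X$ at $x$ is a limit of $X_{x,r_j}$ with $r_j\to0$. Every tangent is a $\CD(0,N)$ space.

We need the defining inequality only for $K=0$. It says that any two absolutely continuous measures
$\mu_i=\rho_i\mm$ with equal finite mass and finite second moments are joined by an optimal plan on geodesics whose
marginals $\mu_t=\rho_t\mm$ satisfy
\[
 \int\rho_t^{1-1/N'}\d\mm\ge(1-t)\int\rho_0^{1-1/N'}\d\mm+t\int\rho_1^{1-1/N'}\d\mm\qquad\text{for all }N'\ge N.
\]
These integrals are finite for large $N'$, by the polynomial volume growth. Since $N'(\rho-\rho^{1-1/N'})$
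increases to $\rho\log\rho$, we get for $\Ent(\rho\mm)=\int\rho\log\rho\d\mm$ that
\begin{equation}\label{eq:ent}
 \Ent(\mu_t)\le(1-t)\Ent(\mu_0)+t\Ent(\mu_1).
\end{equation}
If the supports are compact, we may also allow $\mu_1$ to be singular. Indeed, approximate it by absolutely
continuous measures and use the upper semicontinuity of the integrals above. This gives an optimal plan with
\begin{equation}\label{eq:sing}
 \int\rho_t^{1-1/N}\d\mm\ge(1-t)\int\rho_0^{1-1/N}\d\mm,
\end{equation}
where $\rho_t$ is the density of the absolutely continuous part of $\mu_t$.

Next we recall Cheeger's theorem \cite{C}; see also \cite{HKST}. Up to a null set, a $\CD(K,N)$ space is a countable
union of \emph{charts} $(U,\varphi)$. Here $\mm(U)>0$, the map $\varphi\colon X\to\R^k$ is Lipschitz, and for every
Lipschitz $f$ and almost every $x\in U$ there is a unique linear form $Df(x)$ with
\begin{equation}\label{eq:diff}
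 f(x')=f(x)+Df(x)\bigl(\varphi(x')-\varphi(x)\bigr)+o(\sfd(x,x')).
\end{equation}
The numbers $k$ are bounded, and we call the largest of them the \emph{Cheeger dimension}. The cotangent space
$T_x^*X$ is $(\R^k)^*$ with the norm $p\mapsto\lip(p\circ\varphi)(x)$, where $\lip$ is the pointwise Lipschitz
constant. Its dual is $T_xX$.

The differential extends to $W^{1,2}_\loc$, where it is local and obeys the chain rule, and $|Df|$ is the minimal
weak upper gradient. If $f_j\to f$ in $L^1_\loc$ and $Df_j$ is bounded in $L^2_\loc$, then $f\in W^{1,2}_\loc$ and
$Df_j\to Df$ weakly. In a $\CD(0,N)$ space, a function with $|Df|\le1$ has a $C(N)$-Lipschitz representative. We put
$\Ch(f)=\frac12\int|Df|^2\d\mm$.

A $1$-Lipschitz map $\varphi\colon Y\to V$ from a proper space is a \emph{submetry} if for all $y\in Y$ and $w\in V$
there is $y'$ with $\varphi(y')=\varphi(y)+w$ and $\sfd(y,y')=|w|$. We use two further results.

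\begin{theorem}[Cheeger, Kleiner and Schioppa \cite{CKS}]\label{thm:CKS}
Let $(U,\varphi)$ be a chart of $X$. For almost every $x\in U$, whenever $X_{x,r_j}$ converges to a tangent $Y$, the
maps $r_j^{-1}(\varphi-\varphi(x))$ subconverge to a submetry $Y\to T_xX$.
\end{theorem}

\begin{theorem}[Gigli, Mondino and Savar\'e \cite{GMS}]\label{thm:GMS}
Suppose that $X_j\to Y$ in $\cM$. If $f_j\in L^2(X_j)$ converge in $L^2$ to $f$, then
$\Ch(f)\le\liminf_j\Ch(f_j)$. Moreover, every $f\in L^2(Y)$ is the strong $L^2$-limit of functions $f_j$ with
$\Ch(f_j)\to\Ch(f)$.
\end{theorem}

Finally, we relate the hypotheses of our two theorems. Put $L(w)=|w|^2/2$ on $V$, so that $L$ and $H$ are convex
conjugates.

\begin{lemma}\label{lem:elliptic}
If $V^*$ satisfies \eqref{eq:S} or \eqref{eq:C}, then $V$ is spanned by its elliptic vectors.
\end{lemma}

\begin{proof}
For $v\in\partial H(\xi)$ the function $B$ is convex and nonnegative, and $B(0)=0$.

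Assume \eqref{eq:S}. Then $B(p)\le B(p)+B(-p)\le\Lambda|p|^2$. By Alexandrov's theorem, almost every $v$ admits
$\xi\in\partial L(v)$ and $C$ with $L(v+w)-L(v)-\xi(w)\le C|w|^2$ for all $w$. Taking conjugates gives
$B(p)\ge|p|^2/(4C)$. So almost every vector is elliptic.

Assume \eqref{eq:C}. Then $B(p)\ge B(p)-2B(p/2)+B(0)\ge|p|^2/(4\Lambda)$. Alexandrov's theorem gives the upper bound
in \eqref{eq:elliptic} for almost every $\xi$, with $v=DH(\xi)$. These vectors span $V$, since $H$ is not constant
along any line.
\end{proof}

\section{Rigidity of $\CD(0,N)$ spaces over normed spaces}\label{sec:rigid}

In this section $Y$, $V$ and $\varphi$ are as in Theorem \ref{thm:rigid}, and $o\in Y$ is a fixed point. Since
$\varphi$ is a submetry, $\lip(p\circ\varphi)=|p|$ everywhere for each $p\in V^*$. Hence the differential of
$\varphi$ in any chart is onto, and by the dimension assumption it is invertible. Thus \eqref{eq:diff} holds almost
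everywhere on $Y$ with this map $\varphi$, and the cotangent space is $V^*$ almost everywhere.

Fix an elliptic vector $v$, with $\xi$, $a$ and $B$ as in \eqref{eq:elliptic}. Note that $\partial H(\xi)=\{v\}$.
For $t>0$ we use the cost
\[
 c_t(x,y)=\frac{\sfd(x,y)^2}{2t}-\xi\bigl(\varphi(y)-\varphi(x)\bigr)+tH(\xi).
\]
It has the same optimal plans as $\sfd^2$. It satisfies $c_{s+t}(x,z)\le c_s(x,y)+c_t(y,z)$, with equality along
constant speed geodesics. By Young's inequality $c_t\ge0$, and its zero set is
\[
 Z_t=\{(x,y)\,:\,\varphi(y)-\varphi(x)=tv,\ \sfd(x,y)=t|v|\}.
\]
Replacing $\xi$ by $t\xi$ turns $c_1$ into $tc_t$. Replacing $\xi$ by $-\xi$ interchanges $x$ and $y$.

\subsection{The flow of an elliptic vector}

\begin{lemma}\label{lem:coupling}
For each $t>0$ there is a measure on $Z_t$ with both marginals equal to $\mm$. Moreover,
\begin{equation}\label{eq:div}
 \int Df(v)\d\mm=0
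\end{equation}
for every locally Lipschitz $f$ such that $f$ and $|Df|$ are integrable.
\end{lemma}

\begin{proof}
Let $A$ be compact and let $Z_t(A)$ be its image under the relation $Z_t$. For $\tau>t$ choose a Borel map sending
each $x\in A$ to a point of $Z_\tau(\{x\})$, and let $\mu_1$ be the image of $\mu_0=\mm|_A$. Every optimal plan
between $\mu_0$ and $\mu_1$ has zero $c_\tau$-cost. So the interpolation at time $t/\tau$ is concentrated on
$Z_t(A)$. By \eqref{eq:sing} and H\"older's inequality, $\mm(Z_t(A))\ge(1-t/\tau)^N\mm(A)$. Letting $\tau\to\infty$
we get $\mm(Z_t(A))\ge\mm(A)$. The same holds for the inverse relation.

Suppose that $f,g\in C_c(Y)$ satisfy $f(x)+g(y)\ge0$ on $Z_t$. For $s>0$ we have
$Z_t(\{f\le-s\})\subset\{g\ge s\}$, and hence $\int f^-\d\mm\le\int g^+\d\mm$. In the same way
$\int g^-\d\mm\le\int f^+\d\mm$. Therefore $f(x)+g(y)\mapsto\int(f+g)\d\mm$ is a well-defined positive functional on
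a subspace of $C_c(Z_t)$, and this subspace majorizes every element. By the extension theorem of M.~Riesz the
functional is integration against a Radon measure $\pi_t$ on $Z_t$. Both marginals of $\pi_t$ equal $\mm$.

For a compactly supported Lipschitz $f$ we have $t^{-1}\int(f(y)-f(x))\d\pi_t=0$. Letting $t\to0$, we obtain
\eqref{eq:div} from \eqref{eq:diff} and dominated convergence. The general case follows by a cutoff.
\end{proof}

We call a function $f$ \emph{admissible} if $|f(x)-f(x')|\le C(1+\sfd(x,o)+\sfd(x',o))\,\sfd(x,x')$ for some $C$.
The next lemma is the only place where we use \eqref{eq:ent}.

\begin{lemma}\label{lem:slope}
Let $\mu_0=\rho_0\mm$ and $\mu_1$ have the same finite mass, finite second moments and finite entropy. Suppose that
$\log\rho_0$ and $\psi$ are admissible, and that some coupling of $\mu_0$ and $\mu_1$ is concentrated on
\[
 \Gamma=\{(x,y)\,:\,x\text{ minimizes }\psi+c_1(\cdot,y)\}.
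\]
Then
\[
 \Ent(\mu_1)\ge\Ent(\mu_0)+\int\min_{w\in\partial H(\xi+D\psi)}D\rho_0(w-v)\d\mm.
\]
\end{lemma}

\begin{proof}
By duality every optimal coupling is concentrated on $\Gamma$. Let $\Pi$ be a plan on geodesics for which
\eqref{eq:ent} holds. The convexity of $\rho\log\rho$ gives
\[
 \Ent(\mu_1)-\Ent(\mu_0)\ge\frac{\Ent(\mu_t)-\Ent(\mu_0)}t
 \ge\int\frac{\log\rho_0(\gamma_t)-\log\rho_0(\gamma_0)}t\d\Pi(\gamma).
\]
The last integrand is dominated by $C(1+\sfd(\gamma_0,o)+\sfd(\gamma_1,o))^2$, which is integrable.

For $\Pi$-almost every $\gamma$, both $\psi$ and $\log\rho_0$ are differentiable at $x=\gamma_0$, and $x$ minimizes
$u+\frac12\sfd(\cdot,\gamma_1)^2$, where $u=\psi+\xi\circ\varphi$. Let $l$ be the length of $\gamma$, and let $w$ be
any limit point of $(\varphi(\gamma_t)-\varphi(x))/t$ as $t\to0$. Then $|w|\le l$. Comparing $x$ with nearby points
given by the submetry property, we get $|Du(x)|\le l$. Comparing $x$ with $\gamma_t$, we get $Du(x)(w)\ge l^2$. Thus
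$Du(x)(w)\ge H(Du(x))+L(w)$, which means that $w\in\partial H(\xi+D\psi(x))$.

Fatou's lemma now gives the claimed inequality with $D\rho_0(w)$ in place of $D\rho_0(w-v)$. The two integrals are
equal by \eqref{eq:div}.
\end{proof}

\begin{lemma}\label{lem:flow}
There is a measurable one-parameter group $(T^t)_{t\in\R}$ of measure-preserving maps of $Y$, defined almost
everywhere, such that
\begin{equation}\label{eq:flow}
 \varphi(T^tx)=\varphi(x)+tv\qquad\text{and}\qquad\sfd(T^sx,T^tx)=|t-s||v|.
\end{equation}
\end{lemma}

\begin{proof}
Let $\pi$ be any measure on $Z_1$ with both marginals $\mm$. Take $\rho_0=e^{-\sfd(\cdot,z)}$ for some $z\in Y$, and
let $\mu_1$ be the second marginal of $\rho_0(x)\pi$. Its density is the conditional expectation of $\rho_0(x)$
given $y$. Jensen's inequality gives $\Ent(\mu_1)\le\Ent(\rho_0\mm)$, with equality only if $\rho_0(x)$ is
$\pi$-almost everywhere a function of $y$. Lemma \ref{lem:slope} with $\psi=0$ gives the reverse inequality.

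Letting $z$ run over a countable dense set, we see that $x$ is a function of $y$. By symmetry $y$ is a function of
$x$. So $\pi$ is induced by an almost everywhere invertible map. This also applies to the average of two such
measures, so $\pi$ is unique.

The same argument for $Z_t$ defines $T^t$ for $t>0$. We put $T^{-t}=(T^t)^{-1}$. The group law follows from the
uniqueness. For almost every $x$, \eqref{eq:flow} holds at all rational times. Extending by continuity in $t$ we get
a jointly measurable version.
\end{proof}

\subsection{The flow preserves Sobolev functions}

For a function $f$ we write $f_t=f\circ T^{-t}$.

\begin{proposition}\label{prop:fisher}
Let $W$ be a Lipschitz function such that $W-\sfd(\cdot,o)$ is bounded below. Then $W_t\in W^{1,2}_\loc$ for almost
every $t\in(0,1)$, and
\begin{equation}\label{eq:fisher}
 \int_0^1\!\!\int|DW_t|^2(T^tx)\,e^{-W(x)}\d\mm(x)\d t\le4a^2\int|DW|^2e^{-W}\d\mm.
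\end{equation}
\end{proposition}

\begin{proof}
Put $\rho=e^{-W}$, which is integrable. Given a small $\lambda>0$, choose $R\ge1/\lambda$ so large that
$\bar\rho=\rho\,\mathbf 1_{B(o,R)}$ satisfies $\int(\rho-\bar\rho)\d\mm\le\lambda^2$. Let
$\mu_1=(T^1)_\sharp(\bar\rho\mm)$. Its support $S$ is compact, and $\Ent(\mu_1)=-\int W\bar\rho\d\mm$. We will
construct solutions of a Hamilton--Jacobi equation that approximate $\lambda W_t$.

\smallskip
\emph{Step 1: a variational problem.}
Among plans $\pi$ with second marginal $\mu_1$ and absolutely continuous first marginal $\rho_0\mm$, minimize
\[
 \int c_1\d\pi+\lambda\int(\log\rho_0+2W)\rho_0\d\mm.
\]
The last integral is the entropy relative to the finite measure $\rho\mm$ plus $\int W\rho_0\d\mm$. So the functional
is lower semicontinuous and its sublevel sets are tight. Hence a minimizer exists. From now on $\pi$ and $\rho_0$
refer to it.

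Put $G=\lambda(\log\rho_0+2W)$. Moving a small amount of mass from pairs near $(x,y)$ to pairs near $(x',y)$ shows
that $\rho_0>0$ almost everywhere, and that
\[
 G(x)+c_1(x,y)\le G(x')+c_1(x',y)\qquad\text{for $\pi$-a.e.\ $(x,y)$ and $\mm$-a.e.\ $x'$.}
\]
Define
\[
 b(y)=\operatorname*{ess\,inf}_{x'}\bigl(G(x')+c_1(x',y)\bigr)\quad\text{for }y\in S,
 \qquad \psi(x)=\sup_{y\in S}\bigl(b(y)-c_1(x,y)\bigr).
\]
By Lusin's theorem and the continuity of $c_1$, almost every $x$ satisfies $b\le G(x)+c_1(x,\cdot)$ on all of $S$.
Thus $b$ is bounded above and $\psi\le G$ almost everywhere. The inequality displayed before the definition of $b$
gives $G(x)\le b(y)-c_1(x,y)\le\psi(x)$ for $\pi$-almost every $(x,y)$. Therefore
\begin{equation}\label{eq:EL}
 \psi=\lambda(\log\rho_0+2W)\quad\mm\text{-a.e.},\qquad\psi(x)+c_1(x,y)=b(y)\quad\pi\text{-a.e.}
\end{equation}
Since $S$ is compact, $\psi$ is admissible and $\psi=-\frac12\sfd(\cdot,o)^2+O(1+\sfd(\cdot,o))$. In particular
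$\log\rho_0$ is admissible and $\rho_0$ has Gaussian decay. So Lemma \ref{lem:slope} applies to $\pi$.

\smallskip
\emph{Step 2: the entropy estimate.}
If $w\in\partial H(\xi+D\psi)$, then $w-v\in\partial B(D\psi)$. Hence \eqref{eq:EL}, the convexity of $B$ and the
upper bound in \eqref{eq:elliptic} give
\[
 \lambda\,D\log\rho_0(w-v)=(D\psi-2\lambda DW)(w-v)\ge B(D\psi)-B(2\lambda DW)\ge-4a\lambda^2|DW|^2.
\]
Put $I_\lambda=4a\int|DW|^2\rho_0\d\mm$, which is bounded uniformly in $\lambda$. Put also
$h=\log(\rho_0/\rho)=\psi/\lambda-W$. Lemma \ref{lem:slope} becomes
\begin{equation}\label{eq:hwi}
 \int h\rho_0\d\mm+\int W(\bar\rho-\rho_0)\d\mm\le\lambda I_\lambda.
\end{equation}

Consider the three quantities
\[
 \Delta=\int(\psi-b\circ T^1)\bar\rho\d\mm,\quad
 E_1=\int(h\rho_0-\rho_0+\rho)\d\mm,\quad
 E_2=\int(e^h-1-h)\bar\rho\d\mm.
\]
Each has a nonnegative integrand; for $\Delta$ this is because $c_1(x,T^1x)=0$. Since $\rho_0$ and $\bar\rho$ have
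the same integral, we have
\[
 E_1\le\int h\rho_0\d\mm+\lambda^2\qquad\text{and}\qquad E_2\le-\int h\bar\rho\d\mm.
\]
By \eqref{eq:EL}, $\int b\d\mu_1\ge\int\psi\rho_0\d\mm$. Together with \eqref{eq:hwi} this gives
\[
 \frac\Delta\lambda\le\int(h+W)(\bar\rho-\rho_0)\d\mm
 \le\int h\bar\rho\d\mm-2\int h\rho_0\d\mm+\lambda I_\lambda.
\]
We conclude that
\begin{equation}\label{eq:key}
 \frac\Delta\lambda+2E_1+E_2\le\lambda(I_\lambda+2\lambda).
\end{equation}
Let $\lambda\to0$. From $E_1\to0$ we get $\rho_0\to\rho$ in $L^1$, and so $I_\lambda\to4a\int|DW|^2\rho\d\mm$. From
$E_2\to0$ we get $h\to0$, that is $\psi/\lambda\to W$, in $L^1_\loc$.

\smallskip
\emph{Step 3: the Hopf--Lax evolution.}
For $0<t<1$ put
\[
 u^t(y)=\inf_x\bigl(\psi(x)+c_t(x,y)\bigr).
\]
Because of the growth of $\psi$, the infimum can be restricted to a bounded set when $y$ stays in a bounded set.
Hence $u^t$ is locally Lipschitz. The triangle inequality for the costs gives
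$u^{t+\tau}(y)\le u^t(x)+c_\tau(x,y)$. It also shows that, for almost every $x\in B(o,R)$, the function
$t\mapsto u^t(T^tx)$ is nonincreasing and
\begin{equation}\label{eq:sandwich}
 \psi(x)\ge u^t(T^tx)\ge b(T^1x).
\end{equation}
Since $\Delta/\lambda\to0$, it follows that $u^t\circ T^t/\lambda\to W$ in $L^1_\loc$. Equivalently,
\begin{equation}\label{eq:conv}
 u^t/\lambda\to W_t\quad\text{in }L^1_\loc,\qquad\text{for every }t\in(0,1).
\end{equation}

Fix $t$. For almost every $x$ the function $u^t$ is differentiable at $y=T^tx$. Given $w\in V$ and a small $\tau>0$,
use the submetry property to find $x_\tau$ with
\[
 \varphi(T^{t+\tau}x)-\varphi(x_\tau)=\tau w,\qquad\sfd(x_\tau,T^{t+\tau}x)=\tau|w|.
\]
Then $\varphi(x_\tau)-\varphi(y)=\tau(v-w)$ and $\sfd(x_\tau,y)=O(\tau)$. Therefore
\begin{align*}
 u^t(y)-u^{t+\tau}(T^{t+\tau}x)&\ge u^t(y)-u^t(x_\tau)-c_\tau(x_\tau,T^{t+\tau}x)\\
 &=\tau\bigl[Du^t(y)(w-v)+\xi(w)-L(w)-H(\xi)\bigr]+o(\tau).
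\end{align*}
The supremum of the bracket over $w$ is $B(Du^t(y))$.

The function $g(t)=\int u^t(T^tx)\bar\rho(x)\d\mm(x)$ is nonincreasing, and by \eqref{eq:sandwich} its total
decrease is at most $\Delta$. By Fatou's lemma, $-g'(t)\ge\int B(Du^t(T^tx))\bar\rho(x)\d\mm(x)$ wherever $g$ is
differentiable. The lower bound in \eqref{eq:elliptic} and \eqref{eq:key} now give
\[
 \int_0^1\!\!\int|D(u^t/\lambda)|^2(T^tx)\,\bar\rho(x)\d\mm(x)\d t\le a\,\Delta/\lambda^2\le a(I_\lambda+2\lambda).
\]
The weight $\rho\circ T^{-t}$ is bounded above and below on bounded sets. Let $\lambda\to0$ along a sequence.
Fatou's lemma in $t$, \eqref{eq:conv} and the weak convergence of the differentials yield the proposition.
\end{proof}

The constant in \eqref{eq:fisher} is not sharp. Nevertheless the inequality implies an exact identity, because the
flow only changes $\varphi$ by a constant.

\begin{proposition}\label{prop:lip}
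Each $T^t$ agrees almost everywhere with a $C(N)$-Lipschitz map. For every bounded Lipschitz $f$ and every $t\in\R$,
\begin{equation}\label{eq:commute}
 D(f\circ T^t)=(Df)\circ T^t\qquad\mm\text{-a.e.}
\end{equation}
\end{proposition}

\begin{proof}
Let $W$ be as in Proposition \ref{prop:fisher}. Applying that proposition to $W$ and to $W+f$, we see that
$f_t\in W^{1,2}_\loc$ for almost every $t\in(0,1)$. Fix $p\in V^*$ and put $g=f-p\circ\varphi$. By \eqref{eq:flow},
$Dg_t=Df_t-p$.

Let $\sigma_j(s)=\operatorname{dist}(s,j^{-1}\mathbb Z)$, and apply \eqref{eq:fisher} to $W+M\sigma_j(g)$. By the
chain rule and locality, $|D\sigma_j(g)|=|Dg|$ and $|D\sigma_j(g_t)|=|Dg_t|$ almost everywhere. Divide by $M^2$, let
$j\to\infty$, and then let $M\to\infty$. We obtain
\[
 \int\!\!\int_0^1|Df_t(T^tx)-p|^2\d t\;e^{-W(x)}\d\mm(x)\le4a^2\int|Df-p|^2e^{-W}\d\mm.
\]
We may take $e^{-W}=\chi+\varepsilon e^{-\sfd(\cdot,o)}$ for any compactly supported Lipschitz $\chi\ge0$, and let
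$\varepsilon\to0$. Hence for almost every $x$
\[
 \int_0^1|Df_t(T^tx)-p|^2\d t\le4a^2|Df(x)-p|^2.
\]
This holds simultaneously for a countable dense set of covectors $p$. Letting $p\to Df(x)$, we get
$Df_t=(Df)\circ T^{-t}$ for almost every $t\in(0,1)$.

The flow is measure preserving and continuous in time. So $f_t$ and $(Df)\circ T^{-t}$ depend continuously on $t$ in
$L^2_\loc$, and the identity holds for all $t\in[0,1]$. In particular $f_t$ has a representative with Lipschitz
constant at most $C(N)\|Df\|_\infty$, and $\|Df_t\|_\infty=\|Df\|_\infty$. We can therefore iterate, with no loss in
the constant, and reach all $t\ge0$. Negative times follow by replacing $v$ with $-v$.

Finally, apply the Lipschitz bound to the functions $\min\{\sfd(\cdot,z),n\}$, with $n\in\mathbb N$ and $z$ in a
countable dense set. This shows that $T^t$ is $C(N)$-Lipschitz on a set of full measure. Since that set is dense,
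the map extends to $Y$.
\end{proof}

From now on $T^t$ denotes the Lipschitz representative. By continuity, the group law and \eqref{eq:flow} hold
everywhere.

\subsection{Proof of Theorem \ref{thm:rigid}}

Choose a basis $v_1,\dots,v_k$ of $V$ consisting of elliptic vectors, with flows $T_1,\dots,T_k$. For $s\in\R^k$ put
$\Phi^s=T_1^{s_1}\circ\dots\circ T_k^{s_k}$. The map $(s,y)\mapsto\Phi^s(y)$ is Lipschitz, each $\Phi^s$ preserves
$\mm$, and
\begin{equation}\label{eq:phi}
 \varphi(\Phi^s(y))=\varphi(y)+s_1v_1+\dots+s_kv_k.
\end{equation}

Let $f\ge0$ be a compactly supported Lipschitz function that is not identically zero, and define
\[
 F(y)=\int_{\R^k}f(\Phi^s(y))\d s.
\]
By \eqref{eq:phi}, only a bounded set of parameters $s$ contributes when $y$ stays in a bounded set. So $F$ is
locally Lipschitz, and \eqref{eq:commute} gives $DF=\int(Df)\circ\Phi^s\d s$.

For almost every $(s,y)$, the function $f\circ T_1^{s_1}\circ\dots\circ T_{j-1}^{s_{j-1}}$ is differentiable at
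$T_j^{s_j}\circ\dots\circ T_k^{s_k}(y)$. Its differential there is $Df(\Phi^s(y))$, again by \eqref{eq:commute}.
Hence
\[
 \frac{\partial}{\partial s_j}f(\Phi^s(y))=Df(\Phi^s(y))(v_j).
\]
Integrating in $s$, we find that $DF(y)(v_j)=0$ for almost every $y$ and every $j$. Thus $F$ is constant. The
constant is positive, since $F>0$ wherever $f>0$.

It follows that each set $\{\Phi^s(y):s\in\R^k\}$ meets $\{f>0\}$. As $f$ is arbitrary, this set is dense in $Y$. By
\eqref{eq:phi} it is also closed, and $\varphi$ is injective on it. Hence $\varphi$ is an injective submetry, that
is, an isometry onto $V$. The measure $\varphi_\sharp\mm$ is invariant under translation in each direction $v_j$, so
it is a multiple of the Lebesgue measure. \qed

\section{Tangents of $\CD(K,N)$ spaces}

The Cheeger dimension of a tangent may in principle exceed that of the original space. For this reason Theorem
\ref{thm:rigid} cannot be applied to every tangent. We will show that it applies to statistically typical ones.
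First we check that the hypothesis on the norms is inherited.

\subsection{Stability of the hypothesis}

\begin{lemma}\label{lem:inherit}
Suppose that $(X_j,\sfd_j,\mm_j,o_j)\to Y$ in $\cM$. Suppose also that the cotangent norms of $X_j$ satisfy
\eqref{eq:S} with a fixed $\Lambda$ outside sets $A_j$, where $\mm_j(A_j\cap B(o_j,R))\to0$ for every $R$. Then
almost every cotangent norm of $Y$ satisfies \eqref{eq:S}. The same holds for \eqref{eq:C}.
\end{lemma}

\begin{proof}
Let $f$ be a compactly supported Lipschitz function on $Y$, and let $\theta>0$. We claim that, along a subsequence,
there are uniformly Lipschitz functions $f_j$ on $X_j$, with uniformly bounded supports, which converge to a
function $f^\theta$ and satisfy
\[
 \|f^\theta-f\|_2\le C\theta,\qquad\limsup_j\Ch(f_j)\le\Ch(f)+C\theta.
\]
Here $C$ does not depend on $\theta$.

To prove the claim we use Lipschitz truncation. Take the functions $u_j\to f$ with $\Ch(u_j)\to\Ch(f)$ from Theorem
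\ref{thm:GMS}. After truncating them and multiplying by a cutoff that equals one near the support of $f$, we may
assume that they are uniformly bounded and have uniformly bounded supports. Let $m_j$ be the maximal function of
$|Du_j|$ over balls of radius at most a fixed constant. These functions are bounded in $L^2$, so the sums
$\sum_l4^l\mm_j(\{m_j>2^l\})$ are bounded. By the pigeonhole principle there is a number $M\ge1/\theta$ with
$M^2\mm_j(\{m_j>M\})\le\theta$ along a subsequence. By the Poincar\'e inequality, $u_j$ is $CM$-Lipschitz on
$\{m_j\le M\}$ outside a null set. Extend it from there to a uniformly bounded $CM$-Lipschitz function $f_j$. The
claim follows from locality and the Arzel\`a--Ascoli theorem.

Assume \eqref{eq:S}, and apply the claim to two functions $f$ and $g$. Since the approximations are uniformly
Lipschitz, the contribution of $A_j$ tends to zero when we integrate \eqref{eq:S} over $X_j$. By lower
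semicontinuity, first as $j\to\infty$ and then as $\theta\to0$, we get
\[
 \Ch(f+g)+\Ch(f-g)\le2\Ch(f)+2\Lambda\Ch(g).
\]
To localize, let $f_0,g_0,\chi$ be Lipschitz with $\chi$ compactly supported. Take $f=\chi\,\sigma_j(f_0)$ and
$g=\chi\,\sigma_j(g_0)$, with $\sigma_j$ as in the proof of Proposition \ref{prop:lip}. Then
$Df=\pm\chi Df_0+O(1/j)$ and $Dg=\pm\chi Dg_0+O(1/j)$. The inequality \eqref{eq:S} is unaffected by the signs.
Letting $j\to\infty$ and varying $\chi$, we see that it holds for $p=Df_0$ and $q=Dg_0$ almost everywhere. It
remains to let $f_0$ and $g_0$ run over the rational linear combinations of the components of each chart.

For \eqref{eq:C} the proof is the same, except that we apply the claim to $f+g$ and $f-g$.
\end{proof}

\subsection{Typical tangents}

Let $X$ be a $\CD(K,N)$ space. We work inside a fixed ball of $X$, whose radius is arbitrary. By a theorem of
Hyt\"onen and Kairema \cite{HK}, there are $\delta\in(0,1)$ and finitely many nested sequences of Borel partitions
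$(\mathcal D^i_n)_n$ of this ball with the following properties. The elements of $\mathcal D^i_n$ have diameter at
most $C\delta^n$, and every ball of radius $\delta^{n+2}$ lies in an element of $\mathcal D^i_n$ for some $i$.

For large $n$ the space $X_{x,\delta^n}$ belongs to $\cM$. We call a probability measure $P$ on $\cM$ a
\emph{tangent distribution} at $x$ if it is a weak limit point, as $n\to\infty$, of the averages of the Dirac masses
at $X_{x,\delta^j}$ over the large $j\le n$. Such a $P$ is concentrated on tangents of $X$ at $x$. It is invariant
under the continuous map $\mathcal S\colon\cM\to\cM$ that rescales the distance by $\delta^{-1}$ and renormalizes the
measure.

The next proposition needs no assumption on the norms.

\begin{proposition}\label{prop:typical}
For almost every $x$ and every tangent distribution $P$ at $x$, the following holds. $P$-almost every space $Y$
admits a submetry onto a normed space whose dimension is the Cheeger dimension of $Y$.
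\end{proposition}

\begin{proof}
For a continuous function $F\ge0$ on $\cM$ and $R\in\mathbb N$ define
\[
 F^R(Y,\sfd,\mm,y)=\int F(Y_{y',1})\,(R-\sfd(y,y'))^+\d\mm(y').
\]
This is again a continuous function on $\cM$. We first show that, for almost every $x$ and every tangent
distribution $P$ at $x$,
\begin{equation}\label{eq:rebase}
 \int F^R\d P\le C_R\int F\d P,
\end{equation}
with $C_R$ independent of $F$. It suffices to treat one $F$ and one $R$, since the continuous functions on $\cM$
form a separable space.

Put $G_n(x)=F(X_{x,\delta^n})$, and let $\mathbb E^i_n$ be the conditional expectation with respect to
$\mathcal D^i_n$ and $\mm$. For fixed $i$ and $l\in\mathbb Z$, the functions
$\mathbb E^i_{n+l+1}G_n-\mathbb E^i_{n+l}G_n$ form a bounded martingale difference sequence in $n$. Their Ces\`aro
means therefore tend to zero almost everywhere. By the compactness of $\cM$, a small change of base point changes
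$F$ by a uniformly small amount. So $G_n-\mathbb E^i_{n+l}G_n\to0$ as $l\to\infty$, uniformly in $n$. Summing the
differences, we conclude that for each fixed $l$ the Ces\`aro means of $G_n-\mathbb E^i_{n-l}G_n$ tend to zero
almost everywhere.

Choose $l$ with $R\le\delta^{2-l}$. The ball $B(x,R\delta^n)$ lies in an element of some $\mathcal D^i_{n-l}$. By
doubling, this element has measure at most $C_R\,\mm(B(x,\delta^n))$. Hence
\[
 F^R(X_{x,\delta^n})\le C_R\sum_i\mathbb E^i_{n-l}G_n(x).
\]
Taking Ces\`aro means proves \eqref{eq:rebase}.

Call a point of $\cM$ \emph{recurrent} if it is a limit point of its own forward orbit under $\mathcal S$. The
non-recurrent points form a Borel set, which is $P$-null by the Poincar\'e recurrence theorem. The inequality
\eqref{eq:rebase} extends from continuous to nonnegative Borel functions. Applying it to the indicator function of
this null set, we see that for $P$-almost every $Y$ the space $Y_{y',1}$ is recurrent for almost every $y'\in Y$.

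Fix such a $Y$. Choose a point $y'$ in a chart of maximal dimension, so that $Y_{y',1}$ is recurrent and Theorem
\ref{thm:CKS} applies at $y'$. Recurrence means that $Y$ is isometric to one of its own tangents at $y'$. So $Y$
admits a submetry onto $T_{y'}Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The points in question are covered by countably many measurable sets, on each of which one of \eqref{eq:S} and
\eqref{eq:C} holds with a fixed $\Lambda$. Let $x$ be a density point of one of these sets at which Proposition
\ref{prop:typical} holds. By Lemma \ref{lem:inherit}, the same inequality holds almost everywhere on every tangent
at $x$.

Let $P$ be a tangent distribution at $x$. Then $P$-almost every $Y$ is a $\CD(0,N)$ space with a submetry onto a
normed space $V$ of its Cheeger dimension. As observed at the start of Section \ref{sec:rigid}, the cotangent space
of $Y$ is $V^*$ almost everywhere. So $V^*$ satisfies \eqref{eq:S} or \eqref{eq:C}. By Lemma \ref{lem:elliptic} and
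Theorem \ref{thm:rigid}, $Y$ is isomorphic to $V$ with Lebesgue measure. The Bishop--Gromov inequality gives
$\dim V\le N$. Thus $P(\cN)=1$ for every tangent distribution at $x$.

Consequently, for every neighbourhood $\mathcal U'$ of $\cN$, the set of $n$ with $X_{x,\delta^n}\in\mathcal U'$ has
density one. Given $\mathcal U$, let $\mathcal U'$ consist of the spaces whose rescalings by all factors in
$[1,\delta^{-1}]$ lie in $\mathcal U$. This is again a neighbourhood of $\cN$, and the density statement of the
theorem follows. Since $\cN$ is compact, one of its elements is a tangent at $x$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $x$ be a point as in (1) at which Theorem \ref{thm:main} holds. In every tangent at $x$, the ball of radius $r$
about the base point has measure comparable to $r^s$, for all $r>0$. One of these tangents is a normed space, so $s$
is its dimension. For (2), rescale so that $K\ge-1$ and normalize the measures. Then Lemma \ref{lem:inherit} with
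$A_j=\emptyset$ shows that the limit satisfies the hypothesis of Theorem \ref{thm:main}.
\end{proof}

\subsection{Final remarks}

The hypothesis on the norms entered the proof of Theorem \ref{thm:main} only to provide elliptic vectors. So for an
arbitrary $\CD(K,N)$ space our argument gives an alternative. At almost every point, a typical tangent either is a
normed space, or has a constant cotangent norm whose dual is not spanned by elliptic vectors. In the second case the
unit sphere of that dual norm has zero Gauss curvature almost everywhere. A positive answer to Question \ref{q:2}
would therefore remove the hypothesis from Theorem \ref{thm:main}.

The two inequalities in \eqref{eq:elliptic} have different roles. The upper bound controls the entropy of the
perturbed transport in Step 2 of Proposition \ref{prop:fisher}. The lower bound turns this control into a bound on
the full gradient in Step 3. We need both at the same covector. Either one of \eqref{eq:S} and \eqref{eq:C} supplies
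one bound everywhere, and Alexandrov's theorem supplies the other at almost every vector or covector. The
$\ell^\infty$ norm used in the examples of \cite{KR} has no nonzero elliptic vectors, and it is not covered.

Concerning Question \ref{q:1}, Theorem \ref{thm:main} leaves open the possibility that the norm, or the dimension,
of the approximating normed space changes as the scale decreases, on a set of scales of density zero or by a slow
drift. Excluding this seems to require a version of Theorem \ref{thm:rigid} with error terms that are summable over
the scales.

\begin{thebibliography}{99}

\bibitem{BCL} K. Ball, E. A. Carlen and E. H. Lieb, \emph{Sharp uniform convexity and smoothness inequalities for
trace norms}, Invent. Math. 115 (1994).

\bibitem{BS} E. Bru\`e and D. Semola, \emph{Constancy of the dimension for $\RCD(K,N)$ spaces via regularity of
Lagrangian flows}, Comm. Pure Appl. Math. 73 (2020).

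\bibitem{C} J. Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal.
9 (1999).

\bibitem{CKS} J. Cheeger, B. Kleiner and A. Schioppa, \emph{Infinitesimal structure of differentiability spaces, and
metric differentiation}, Anal. Geom. Metr. Spaces 4 (2016).

\bibitem{F} H. Furstenberg, \emph{Ergodic fractal measures and dimension conservation}, Ergodic Theory Dynam. Systems
28 (2008).

\bibitem{G} N. Gigli, \emph{The splitting theorem in non-smooth context}, arXiv:1302.5555.

\bibitem{GMR} N. Gigli, A. Mondino and T. Rajala, \emph{Euclidean spaces as weak tangents of infinitesimally
Hilbertian metric measure spaces with Ricci curvature bounded below}, J. Reine Angew. Math. 705 (2015).

\bibitem{GMS} N. Gigli, A. Mondino and G. Savar\'e, \emph{Convergence of pointed non-compact metric measure spaces and
stability of Ricci curvature bounds and heat flows}, Proc. Lond. Math. Soc. 111 (2015).

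\bibitem{HKST} J. Heinonen, P. Koskela, N. Shanmugalingam and J. T. Tyson, \emph{Sobolev spaces on metric measure
spaces}, Cambridge University Press, 2015.

\bibitem{H} M. Hochman, \emph{Dynamics on fractals and fractal distributions}, arXiv:1008.3731.

\bibitem{HK} T. Hyt\"onen and A. Kairema, \emph{Systems of dyadic cubes in a doubling metric space}, Colloq. Math. 126
(2012).

\bibitem{JKO} R. Jordan, D. Kinderlehrer and F. Otto, \emph{The variational formulation of the Fokker--Planck
equation}, SIAM J. Math. Anal. 29 (1998).

\bibitem{J} N. Juillet, \emph{Geometric inequalities and generalized Ricci bounds in the Heisenberg group}, Int. Math.
Res. Not. (2009).

\bibitem{KR} C. Ketterer and T. Rajala, \emph{Failure of topological rigidity results for the measure contraction
property}, Potential Anal. 42 (2015), arXiv:1403.3105.

\bibitem{LD} E. Le Donne, \emph{Metric spaces with unique tangents}, Ann. Acad. Sci. Fenn. Math. 36 (2011).

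\bibitem{Li} S. Li, \emph{The measure contraction property and rectifiability}, arXiv:2610.39083.

\bibitem{LV} J. Lott and C. Villani, \emph{Ricci curvature for metric-measure spaces via optimal transport}, Ann. of
Math. 169 (2009).

\bibitem{M} M. Magnabosco, \emph{Examples of $\CD(0,N)$ spaces with non-constant dimension}, arXiv:2310.05738.

\bibitem{MMR} M. Magnabosco, A. Mondino and T. Rossi, \emph{On the rectifiability of $\CD(K,N)$ and $\MCP(K,N)$ spaces
with unique tangents}, preprint, 2025.

\bibitem{MR} M. Magnabosco and T. Rossi, \emph{Sub-Finsler Carnot groups do not satisfy the curvature-dimension
condition}, arXiv:2612.07494.

\bibitem{MN} A. Mondino and A. Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature
bounds}, J. Eur. Math. Soc. 21 (2019).

\bibitem{O} S. Ohta, \emph{Finsler interpolation inequalities}, Calc. Var. Partial Differential Equations 36 (2009).

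\bibitem{OV} F. Otto and C. Villani, \emph{Generalization of an inequality by Talagrand and links with the logarithmic
Sobolev inequality}, J. Funct. Anal. 173 (2000).

\bibitem{R} T. Rajala, \emph{Interpolated measures with bounded density in metric spaces satisfying the
curvature-dimension conditions of Sturm}, J. Funct. Anal. 263 (2012).

\bibitem{S1} K.-T. Sturm, \emph{On the geometry of metric measure spaces. I}, Acta Math. 196 (2006).

\bibitem{S2} K.-T. Sturm, \emph{On the geometry of metric measure spaces. II}, Acta Math. 196 (2006).

\bibitem{V} C. Villani, \emph{Optimal transport. Old and new}, Springer, 2009.

\end{thebibliography}

\end{document}
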